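\documentclass[11pt]{amsart}

\usepackage{amsmath, amsthm, amssymb, mathtools}
\usepackage[textheight=8.9in, textwidth=6.5in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\theoremstyle{definition}
\newtheorem*{example*}{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\calW}{\mathcal{W}}
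\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fP}{\mathfrak{P}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Equidistribution of singular moduli modulo split primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
If $4p=t^2+Dv^2$ with $t\neq 0$, then the singular moduli of discriminant $-D$ reduce modulo the prime $p$ to distinct elements of $\F_p$. There are at most $p^{1/2+o(1)}$ of them, too few for a direct use of the Weil bound. We prove that these sets are equidistributed in $\F_p$, apart from exceptional discriminants that together account for at most $p^{1/2+\varepsilon}$ elements. As a consequence, the $j$-invariants of the elliptic curves over $\F_p$ with trace $t$ are equidistributed for all but $p^{\varepsilon}$ of the traces $|t|\le(2-\varepsilon)\sqrt p$. Outside an exceptional set of the same size, and for every prime above $p$, the reduction of a singular modulus is also asymptotically independent of the position of its CM point in the fundamental domain.
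\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

Let $-D<0$ be a discriminant, and let $\calQ_D$ be the set of reduced primitive positive definite integral binary quadratic forms of discriminant $-D$. Its cardinality is the class number $h(D)$. Each $Q\in\calQ_D$ has a root $\alpha_Q$ in the standard fundamental domain for $\Gamma\coloneqq\SL_2(\Z)$ acting on the upper half-plane $\bbH$. The values of $j(\tau)=q^{-1}+744+\cdots$ at these points are the {\it singular moduli} of discriminant $-D$, and they are the roots of the {\it Hilbert class polynomial}
\[
H_D(X)\coloneqq\prod_{Q\in\calQ_D}\bigl(X-j(\alpha_Q)\bigr)\in\Z[X].
\]
Their distribution over $\C$ is given by a theorem of Duke, which Clozel and Ullmo extended to non-fundamental discriminants.

\begin{theorem*}[Duke \cite{Duke}, Clozel--Ullmo \cite{CU}]
As $D\to\infty$, the points $\alpha_Q$ with $Q\in\calQ_D$ become equidistributed in $\Gamma\backslash\bbH$ for the hyperbolic probability measure $\mu$.
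\end{theorem*}

Much is also known when a prime is fixed and $D$ grows. Michel \cite{Michel2004} determined how the roots of $H_D$ are distributed among the supersingular invariants at an inert prime. Aka, Luethi, Michel and Wieser \cite{ALMW} treated several such primes at once, and Herrero, Menares and Rivera-Letelier \cite{HMR} studied the $p$-adic limits.

We consider the primes at which $H_D$ has $h(D)$ distinct rational roots. Throughout, $p$ is a large prime and
\[
\calD_p\coloneqq\{D>0\ :\ -D\equiv 0,1\!\!\pmod 4,\ \ 4p=t^2+Dv^2\ \text{for some integers } t,v\ge1\}.
\]
By Deuring's theory (see \cite{Deuring} or \cite[\S\S13--14]{Cox}), if $D\in\calD_p$, then the set $R_D\subset\F_p$ of roots of $H_D$ has $h(D)$ elements. It consists of the $j$-invariants of the elliptic curves over $\F_p$ whose endomorphism ring is the order $\calO_D$ of discriminant $-D$. The sets $R_D$ partition the ordinary $j$-invariants in $\F_p$, and so
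\begin{equation}\label{total}
\sum_{D\in\calD_p}h(D)=p+O(\sqrt p\log p).
\end{equation}
For $0<|t|<2\sqrt p$, the curves with $p+1-t$ points form an isogeny class. Their $j$-invariants make up the set
\begin{equation}\label{Jt}
J_p(t)=\bigsqcup_{\substack{D\in\calD_p,\ v\ge1\\ Dv^2=4p-t^2}}R_D .
\end{equation}

\begin{example*}
Since $4\cdot59=12^2+23\cdot2^2$, we have $23\in\calD_{59}$. Accordingly,
\begin{align*}
H_{23}(X)&=X^3+3491750X^2-5151296875X+12771880859375\\
&\equiv(X-20)(X-42)(X-44)\pmod{59}.
\end{align*}
\end{example*}

One expects the sets $R_D$ and $J_p(t)$ to be evenly spread over the residues $0,1,\dots,p-1$ when they are large. We measure this by the {\it discrepancy} of a nonempty set $R\subset\F_p$,
\[
\delta(R)\coloneqq\sup_{I}\left|\frac{\#\{x\in R: x/p\in I\}}{\#R}-|I|\right|,
\]
where $I$ runs over the arcs of $\R/\Z$. The related question for the roots of one fixed polynomial to varying prime moduli was answered in degree two by Duke, Friedlander and Iwaniec \cite{DFI} and by T\'oth \cite{Toth}.

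The difficulty is that an isogeny class has at most $p^{1/2+o(1)}$ elements, which is the size of the error in the Weil bound. The closest earlier results that we know concern unions of many classes. Birch \cite{Birch} proved the Sato--Tate law for the curves over $\F_p$, and Michel \cite{Michel1995} bounded the corresponding Weyl sums in one-parameter families, twisted by additive characters (see \cite{BSSV} for further results of this kind). These bounds count the $j$ in an interval whose trace lies in a given range, with error $O(p^{3/4+\varepsilon})$. They therefore give equidistribution for the union of $p^{1/4+\varepsilon}$ consecutive isogeny classes away from the ends of the Hasse interval. We are not aware of any earlier result that separates the classes.

Our first theorem does so in mean square. It should be compared with the trivial bound \eqref{total}.

\begin{theorem}\label{MeanSquare}
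For primes $p$, we have
\[
\sum_{D\in\calD_p}h(D)\,\delta(R_D)^2\ll p^{5/6}(\log p)^3 .
\]
\end{theorem}

This estimate still allows about $p^{1/3}$ isogeny classes of typical size to be badly distributed. Our main theorem lowers that number to $p^{\varepsilon}$, and it keeps track of the points $\alpha_Q$ as well. Let $\fP$ be a prime above $p$ of the ring of algebraic integers in $\C$. For $D\in\calD_p$ and $Q\in\calQ_D$, we write $j_{\fP}(Q)\in\F_p$ for the reduction of $j(\alpha_Q)$ modulo $\fP$. Given a $\Gamma$-invariant function $F$ on $\bbH$ and a polynomial $P\in\F_p[X]$, we define the {\it twisted trace}
\begin{equation}\label{trace}
\bt_{\fP}(D;F,P)\coloneqq\sum_{Q\in\calQ_D}F(\alpha_Q)\,\e_p\bigl(P(j_{\fP}(Q))\bigr),
\end{equation}
where $\e_p(x)\coloneqq e^{2\pi ix/p}$. For $0<\eta<1$, we call the pair $(F,P)$ {\it $\eta$-admissible} if
\[
1\le\deg P\le\eta^{-1},\qquad |F(\tau)|\le1,\qquad |F(\tau)-F(\tau')|\le\eta^{-1}\dist(\tau,\tau')
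\]
for all $\tau,\tau'\in\bbH$, where $\dist$ is the hyperbolic distance.

\begin{theorem}\label{Main}
For every $\varepsilon>0$ there are constants $c>0$ and $p_0$ with the following property. Let $p\ge p_0$ be prime, let $\eta\coloneqq\exp(-c\log p/\log\log p)$, and let $(F,P)$ be $\eta$-admissible. Then there is a set $\calE\subset\calD_p$ with
\[
\sum_{D\in\calE}h(D)\le p^{1/2+\varepsilon}
\]
such that, for every $D\in\calD_p\setminus\calE$ and every prime $\fP$ above $p$, we have
\[
|\bt_{\fP}(D;F,P)|\le\eta\,h(D).
\]
\end{theorem}

The case $F=1$ gives the following statement about isogeny classes.

\begin{corollary}\label{Isogeny}
For every $\varepsilon>0$ there is a constant $c>0$ such that, for all sufficiently large primes $p$, the inequality
\[
\delta(J_p(t))\le\exp\left(-\frac{c\log p}{\log\log p}\right)
\]
holds in the following ranges.

\noindent
1) It holds for all but at most $p^{\varepsilon}$ of the integers $t$ with $0<|t|\le(2-\varepsilon)\sqrt p$.

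\noindent
2) It holds for all but at most $p^{1/6+\varepsilon}$ of the integers $t$ with $0<|t|<2\sqrt p$.
\end{corollary}

General functions $F$ give a joint version of Duke's theorem.

\begin{corollary}\label{Joint}
Let $\varepsilon>0$. For all sufficiently large primes $p$ there is a set $\calE_p\subset\calD_p$, with $\sum_{D\in\calE_p}h(D)\le p^{1/2+\varepsilon}$, such that the following is true. Along any sequence of triples $(p,D,\fP)$ with $p\to\infty$, $D\in\calD_p\setminus\calE_p$ and $\fP\mid p$, the points
\[
\left(\alpha_Q,\ \frac{j_{\fP}(Q)}{p}\right)\in(\Gamma\backslash\bbH)\times(\R/\Z)\qquad(Q\in\calQ_D)
\]
become equidistributed for the product of $\mu$ and Lebesgue measure.
\end{corollary}

\begin{remark*}
We expect that there are no exceptions at all in Corollary~\ref{Isogeny}~1), but we do not prove this. In particular, our results say nothing about any one prescribed trace. A single isogeny class in that range has $p^{1/2+o(1)}$ elements, so any fixed exponent below $1/2$ in Theorem~\ref{Main} would remove all of these exceptions.
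\end{remark*}

The proofs combine two classical ideas. We translate a sum over the class group by ideals of small norm, as in Linnik's ergodic method \cite{Linnik1968}. We then apply H\"older's inequality, complete the sum and use the Weil bound, as Davenport--Erd\H{o}s \cite{DE} and Burgess \cite{Burgess} did for character sums. For Theorem~\ref{Main} we translate by the divisors of one ideal, whose norm $n$ has many prime factors. Every moment then lives on the same curve $X_0(n)$, so high moments cost very little. Moreover, the values of $F$ at all of the translates are determined by one point of $X_0(n)(\C)$, a surface of area about $n$.

In Section~\ref{Section2} we bound exponential sums on $X_0(n)$, show that almost all quadratic fields have many small split primes, and prove Theorem~\ref{MeanSquare}. In Section~\ref{Section3} we use Heegner points to bound the twisted traces by moments on $X_0(n)$. Theorem~\ref{Main} and its corollaries are proved in Section~\ref{Section4}.

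\section{Exponential sums on modular curves and the proof of Theorem~\ref{MeanSquare}}\label{Section2}

\subsection{The Weil bound on $X_0(n)$}

We use the following form of Weil's estimate.

\begin{theorem*}[Weil; see {\cite[Theorem 5]{Bombieri}}]
Let $X/\F_p$ be a smooth projective geometrically irreducible curve of genus $g$. If $G\in\F_p(X)$ is not of the form $H^p-H$ with $H\in\overline{\F}_p(X)$, then
\[
\Bigl|\sum_{x\in X(\F_p),\ G(x)\ne\infty}\e_p(G(x))\Bigr|\le(2g-2+2\deg G)\sqrt p .
\]
\end{theorem*}

Let $n$ be squarefree and prime to $p$, and put $\psi(n)\coloneqq\prod_{\ell\mid n}(\ell+1)$. We recall some standard facts (see \cite{KM}). The curve $Y_0(n)$ over $\Z[1/n]$ is the coarse moduli space of pairs $(E,C)$, where $C$ is a cyclic subgroup of order $n$ of an elliptic curve $E$. It is finite of degree $\psi(n)$ over the $j$-line. Over $\F_p$, its compactification $X_0(n)$ is smooth and geometrically irreducible, has genus at most $\psi(n)/12$, and has at most $\psi(n)$ cusps. We write $Y_n\coloneqq Y_0(n)(\F_p)$, so that
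\begin{equation}\label{points}
\#Y_n\le p+\psi(n)\sqrt p .
\end{equation}

For $d\mid n$, let $C_d\subset C$ be the subgroup of order $d$, and define
\[
j_d(E,C)\coloneqq j(E/C_d).
\]
This regular function on $Y_0(n)$ is the composite of $j_1$ with an Atkin--Lehner involution, so it has degree $\psi(n)$. At the cusp $\infty$, where $q$ is a local parameter, its expansion is $q^{-d}+744+\cdots$.

\begin{lemma}\label{WeilLemma}
Let $P\in\F_p[X]$ have degree $s$ with $1\le s<p$, and let $r\ge1$. Suppose that at least one and at most $2r$ of the elements $b_d\in\F_p$, $d\mid n$, are nonzero. Then we have
\[
\Bigl|\sum_{x\in Y_n}\e_p\Bigl(\sum_{d\mid n}b_dP(j_d(x))\Bigr)\Bigr|\le6rs\,\psi(n)\sqrt p .
\]
\end{lemma}

\begin{proof}
Let $G\coloneqq\sum_d b_dP(j_d)$, and let $d_0$ be the largest $d$ with $b_d\ne0$. Then $G$ has a pole of order $d_0s$ at $\infty$. This order is prime to $p$, so $G$ is not of the form $H^p-H$. We also have $\deg G\le2rs\psi(n)$. Weil's theorem bounds the sum over the points of $X_0(n)(\F_p)$ that are not poles by $(\frac16+4rs)\psi(n)\sqrt p$. Removing the remaining cusps changes the sum by at most $\psi(n)$.
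\end{proof}

\subsection{Small split primes}

For $z\ge2$, let $\calL(z)$ be the set of primes in $(z,2z]$. We call an imaginary quadratic field {\it $z$-poor} if fewer than a quarter of the primes in $\calL(z)$ split in it. We call $D$ $z$-poor if $\Q(\sqrt{-D})$ is. The next lemma is a form of Linnik's argument on the least quadratic non-residue \cite{Linnik1942}.

\begin{lemma}\label{Poor}
Fix $A\ge2$. If $p$ is sufficiently large and $(\log p)^A\le z\le p$, then we have
\[
\sum_{\substack{D\in\calD_p\\ D\ z\text{-poor}}}h(D)\ll p^{1/2+5/A}(\log p)^2 .
\]
\end{lemma}

\begin{proof}
Put $L\coloneqq\#\calL(z)$. For large $p$ we have $L\ge z/(2\log z)\ge4\log(4p)$. Let $\chi$ be the quadratic character of a $z$-poor field whose discriminant is at most $4p$ in absolute value. At most $\log(4p)\le L/4$ primes of $\calL(z)$ ramify in this field, and fewer than $L/4$ split. Hence
\[
\sum_{\ell\in\calL(z)}\chi(\ell)\le-\frac L4 .
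\]

Let $k\coloneqq\lceil3\log p/\log z\rceil$, so that $k\log z\le4\log p$ and $(2z)^k\ge(4p)^2$. Write $(\sum_{\ell\in\calL(z)}\chi(\ell))^k=\sum_{m\le(2z)^k}a_m\chi(m)$, where $a_m$ counts the ordered factorizations of $m$ into $k$ primes of $\calL(z)$. Then $\sum a_m^2\le k!\,L^k$. The large sieve inequality \cite[Theorem 7.13]{IK} states that
\[
\sum_{f\le U}\ \sum_{\substack{\chi\bmod f\\ \text{primitive}}}\Bigl|\sum_{m\le V}a_m\chi(m)\Bigr|^2\le(U^2+V)\sum_{m\le V}|a_m|^2 .
\]
Taking $U=4p$ and $V=(2z)^k$, we find that the number of such fields is at most
\[
2(2z)^k\,k!\,L^k\left(\frac4L\right)^{2k}\le2(64k\log z)^k\le2(256\log p)^{\frac{4\log p}{A\log\log p}}\le p^{5/A}.
\]

An imaginary quadratic field has at most twelve integers of norm $p$, so it equals $\Q(\sqrt{t^2-4p})$ for at most six integers $t$. The bound $h(D)\ll\sqrt D\log D$ gives $\#J_p(t)\ll\sqrt p(\log p)^2$ for each of them, and the lemma follows from \eqref{Jt}.
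\end{proof}

\subsection{Proof of Theorem~\ref{MeanSquare}}

For $a\in\F_p^\times$, let $W_D(a)\coloneqq\sum_{j\in R_D}\e_p(aj)$. The Erd\H{o}s--Tur\'an inequality states that, for $1\le H<p$,
\begin{equation}\label{ET}
\delta(R_D)\ll\frac1H+\frac1{h(D)}\sum_{1\le a\le H}\frac{|W_D(a)|}{a}.
\end{equation}
By \eqref{ET} with $H=p-1$ and the Cauchy--Schwarz inequality, it is enough to show, uniformly in $a$, that
\begin{equation}\label{WeylMean}
\sum_{D\in\calD_p}\frac{|W_D(a)|^2}{h(D)}\ll p^{5/6}\log p .
\end{equation}
We take $z\coloneqq p^{1/6}$, $\calL\coloneqq\calL(z)$ and $L\coloneqq\#\calL$. By Lemma~\ref{Poor} with $A=30$, we may discard the $z$-poor $D$. We also discard $D=3$ and $D=4$. The remaining sets $R_D$ lie in $\F_p'\coloneqq\F_p\setminus\{0,1728\}$.

For each $j\in\F_p'$, choose a curve $E_j/\F_p$ with invariant $j$, and let $t_j$ be its trace. Since $\operatorname{Aut}(E_j)=\{\pm1\}$, the points of $Y_n$ above $j$ correspond to the Frobenius-stable cyclic subgroups of $E_j$ of order $n$. For $\ell\in\calL$, let
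\[
u_\ell(j)\coloneqq\sum_{C}\e_p\bigl(a\,j(E_j/C)\bigr),
\]
where $C$ runs over the stable subgroups of order $\ell$. If $\ell\neq\ell'$, then Lemma~\ref{WeilLemma} gives
\begin{equation}\label{off}
\sum_{j\in\F_p'}u_\ell(j)\overline{u_{\ell'}(j)}=\sum_{x\in Y_{\ell\ell'}}\e_p\bigl(aj_\ell(x)-aj_{\ell'}(x)\bigr)+O(z^2)\ll z^2\sqrt p .
\end{equation}

Next, we have $|u_\ell(j)|\le2$ unless Frobenius acts on $E_j[\ell]$ as a scalar. In that case $\ell^2\mid4p-t_j^2$, and $j\in R_D$ with $4p-t_j^2=Dv^2$ and $\ell\mid v$. There are $O(\sqrt p/\ell^2)$ such traces, and each accounts for $O(\sqrt p(\log p)^2/\ell)$ such $j$. Since always $|u_\ell(j)|\le\ell+1$, we obtain
\begin{equation}\label{diag}
\sum_{j\in\F_p'}|u_\ell(j)|^2\ll p+\frac{p(\log p)^2}{\ell}\ll p .
\end{equation}

Let $U(j)$ be the sum of $u_\ell(j)$ over the $\ell\in\calL$ that do not divide $4p-t_j^2$. At most six primes of $\calL$ are omitted, and so
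\[
|U(j)|^2\le2\Bigl|\sum_{\ell\in\calL}u_\ell(j)\Bigr|^2+12\sum_{\ell\in\calL}|u_\ell(j)|^2 .
\]
By \eqref{off} and \eqref{diag}, it follows that
\begin{equation}\label{Ubound}
\sum_{j\in\F_p'}|U(j)|^2\ll Lp+L^2z^2\sqrt p .
\end{equation}

Now fix one of the remaining $D$. The number $t_j^2$ takes the same value $t^2$ for all $j\in R_D$. Suppose that $\ell\nmid4p-t^2$. If $\ell$ is inert in $\calO_D$, then $E_j$ has no stable subgroup of order $\ell$. If $\ell$ splits, then it has exactly two, namely the kernels of the two ideals above $\ell$, and the action of each of these ideals permutes $R_D$ (see \cite[\S2]{Sutherland}). Therefore $\sum_{j\in R_D}U(j)=2N_DW_D(a)$, where $N_D\ge L/4-6$ is the number of split $\ell\in\calL$ not dividing $4p-t^2$. The Cauchy--Schwarz inequality gives
\[
\frac{|W_D(a)|^2}{h(D)}\ll\frac1{L^2}\sum_{j\in R_D}|U(j)|^2 .
\]
The sets $R_D$ are disjoint, so by \eqref{Ubound} the sum over $D$ is $O(p/L+z^2\sqrt p)=O(p^{5/6}\log p)$. This proves \eqref{WeylMean}.\qed

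\section{Heegner points and moments on $X_0(n)$}\label{Section3}

In this section $n$ is squarefree and prime to $p$, and $M$ is the number of its divisors. We fix an $\eta$-admissible pair $(F,P)$, where $1/p<\eta<1$, and we put $s\coloneqq\deg P$. For a vector $w=(w_d)_{d\mid n}$ of complex numbers and $x\in Y_n$, we define
\begin{equation}\label{Sw}
S_w(x)\coloneqq\frac1M\sum_{d\mid n}w_d\,\e_p\bigl(P(j_d(x))\bigr).
\end{equation}
We first bound the moments of $S_w$, and then we relate these functions to the twisted traces.

\subsection{Moments}

\begin{lemma}\label{Moments}
If $|w_d|\le1$ for all $d\mid n$, then for every integer $r$ with $1\le r<p$ we have
\[
\sum_{x\in Y_n}|S_w(x)|^{2r}\le\frac{r!}{M^r}\,\#Y_n+6rs\,\psi(n)\sqrt p .
\]
\end{lemma}

\begin{proof}
Expanding the power, we see that the left-hand side is at most
\[
\frac1{M^{2r}}\sum_{\substack{d_1,\dots,d_r\mid n\\ d_1',\dots,d_r'\mid n}}\Bigl|\sum_{x\in Y_n}\e_p\Bigl(\sum_{d\mid n}b_dP(j_d(x))\Bigr)\Bigr|,
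\]
where $b_d\coloneqq\#\{i:d_i=d\}-\#\{i:d_i'=d\}$. Since $|b_d|\le r<p$, all of the $b_d$ vanish in $\F_p$ only if $(d_i')$ is a permutation of $(d_i)$. There are at most $r!\,M^r$ such tuples, and for them the inner sum is $\#Y_n$. Lemma~\ref{WeilLemma} applies to every other tuple.
\end{proof}

\subsection{Heegner points and their reductions}

We say that $D\in\calD_p$ is {\it split at $n$} if $\left(\frac{-D}{\ell}\right)=1$ for every prime $\ell\mid n$. In this case $\calO_D$ has an invertible ideal $\fn$ with $\calO_D/\fn\cong\Z/n\Z$. We fix one, and for $d\mid n$ we let $\fn_d\coloneqq\fn+d\calO_D$ be its divisor of norm $d$.

The map $Q\mapsto\Z+\Z\alpha_Q$ identifies $\calQ_D$ with the class group $\Cl(D)$ of $\calO_D$. If $\fa$ corresponds to $Q$, then we write $F(\fa)$ and $j_{\fP}(\fa)$ for $F(\alpha_Q)$ and $j_{\fP}(Q)$. We fix representatives $\gamma_1,\dots,\gamma_{\psi(n)}$ for $\Gamma_0(n)\backslash\Gamma$, and we let
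\[
\Omega\coloneqq\left\{\tau\in\bbH:|\operatorname{Re}\tau|\le\tfrac12,\ \ \tfrac{\sqrt3}2\le\operatorname{Im}\tau\le\sqrt p\right\}.
\]
Since $\operatorname{Im}\alpha_Q\le\sqrt D/2\le\sqrt p$, this region contains $\alpha_Q$ for all $D\in\calD_p$ and $Q\in\calQ_D$.

\begin{lemma}\label{Heegner}
Suppose that $D\in\calD_p$ is split at $n$, that $\fP\mid p$, and that $\fa\in\Cl(D)$. Then the following are true.

\noindent
1) There is a point $x_{\fa}\in Y_n$ such that $j_d(x_{\fa})=j_{\fP}(\fa\fn_d^{-1})$ for all $d\mid n$.

\noindent
2) There are $\tau\in\Omega$ and $1\le i\le\psi(n)$ such that $F(\fa\fn_d^{-1})=F(d\cdot\gamma_i\tau)$ for all $d\mid n$.
\end{lemma}

\begin{proof}
Consider the Heegner point $\xi\coloneqq(\C/\fa,\ \fa\fn^{-1}/\fa)\in Y_0(n)(\C)$. The quotient of $\C/\fa$ by the subgroup of order $d$ of $\fa\fn^{-1}/\fa$ is $\C/\fa\fn_d^{-1}$.

The point $\xi$ is defined over the ring class field of $\calO_D$ (see \cite{Gross}). The prime $p$ does not divide $D$ and is the norm of $(t+v\sqrt{-D})/2\in\calO_D$, so it splits completely in that field. The number $j_1(\xi)$ is an algebraic integer and $Y_0(n)$ is finite over the $j$-line, so $\xi$ reduces modulo $\fP$ to a point $x_{\fa}\in Y_0(n)(\F_p)$. The functions $j_d$ commute with reduction, which proves 1).

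Under the identification $Y_0(n)(\C)=\Gamma_0(n)\backslash\bbH$, a point $\tau'$ represents the curve $\C/(\Z+\Z\tau')$ with the subgroup generated by $1/n$. The quotient by the subgroup of order $d$ is isomorphic to $\C/(\Z+\Z d\tau')$. If $\fa$ corresponds to $Q$, then $\xi$ is represented by $\tau'=\gamma_i\alpha_Q$ for some $i$. This proves 2) with $\tau=\alpha_Q$.
\end{proof}

The second part of the lemma severely limits the vectors $(F(\fa\fn_d^{-1}))_{d\mid n}$ that can occur.

\begin{lemma}\label{Net}
There is a set $\calW$ of vectors $(w_d)_{d\mid n}$ with $|w_d|\le1$, depending only on $F$, $n$, $\eta$ and $p$, such that
\[
\#\calW\ll\psi(n)\,\eta^{-4}\log p
\]
and such that the following holds. For every $D\in\calD_p$ that is split at $n$ and every $\fa\in\Cl(D)$, some $w\in\calW$ satisfies
\[
|F(\fa\fn_d^{-1})-w_d|\le\frac\eta2\qquad\text{for all } d\mid n .
\]
\end{lemma}

\begin{proof}
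Take a grid in $\Omega$ with spacing $\eta^2/6$ in the coordinates $\operatorname{Re}\tau$ and $\log\operatorname{Im}\tau$. It has $O(\eta^{-4}\log p)$ points, and every $\tau\in\Omega$ lies within hyperbolic distance $(1+2/\sqrt3)\eta^2/6\le\eta^2/2$ of a grid point $\tau_0$. Let $\calW$ consist of the vectors $(F(d\cdot\gamma_i\tau_0))_{d\mid n}$, where $\tau_0$ is a grid point and $1\le i\le\psi(n)$. Each map $\tau\mapsto d\cdot\gamma_i\tau$ is an isometry of $\bbH$, and so
\[
|F(d\cdot\gamma_i\tau)-F(d\cdot\gamma_i\tau_0)|\le\eta^{-1}\dist(\tau,\tau_0)\le\frac\eta2 .
\]
Lemma~\ref{Heegner}~2) completes the proof.
\end{proof}

\subsection{Large twisted traces}

We can now bound the contribution of the exceptional discriminants that are split at $n$.

\begin{proposition}\label{OneLevel}
Let $\calE(n)$ be the set of $D\in\calD_p$ that are split at $n$ and satisfy $|\bt_{\fP}(D;F,P)|>\eta h(D)$ for some $\fP\mid p$. Then for every integer $r$ with $1\le r<p$ we have
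\[
\sum_{D\in\calE(n)}h(D)\ll\left(\frac2\eta\right)^{2r}\frac{\psi(n)\log p}{\eta^4}\left(\frac{r!}{M^r}\,\#Y_n+rs\,\psi(n)\sqrt p\right),
\]
where the implied constant is absolute.
\end{proposition}

\begin{proof}
For each $D\in\calE(n)$ we fix one prime $\fP$ for which the trace is large, and we let $x_{\fa}$ be the corresponding points from Lemma~\ref{Heegner}~1). Multiplication by $\fn_d^{-1}$ permutes $\Cl(D)$. Averaging over $d\mid n$, we obtain
\[
\bt_{\fP}(D;F,P)=\sum_{\fa\in\Cl(D)}\frac1M\sum_{d\mid n}F(\fa\fn_d^{-1})\,\e_p\bigl(P(j_d(x_{\fa}))\bigr).
\]
By Lemma~\ref{Net}, the average over $d$ differs by at most $\eta/2$ from $S_w(x_{\fa})$ for some $w\in\calW$. It follows that
\[
\sum_{\fa\in\Cl(D)}\max_{w\in\calW}|S_w(x_{\fa})|\ge\frac\eta2\,h(D),
\]
and then H\"older's inequality gives
\begin{equation}\label{Holder}
\left(\frac\eta2\right)^{2r}h(D)\le\sum_{\fa\in\Cl(D)}\ \sum_{w\in\calW}|S_w(x_{\fa})|^{2r}.
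\end{equation}

As $\fa$ runs over $\Cl(D)$, the value $j_1(x_{\fa})=j_{\fP}(\fa)$ runs exactly once over $R_D$, whichever $\fP$ was chosen. The sets $R_D$ are disjoint, so distinct pairs $(D,\fa)$ give distinct points of $Y_n$. Summing \eqref{Holder} over $D$ therefore gives
\[
\left(\frac\eta2\right)^{2r}\sum_{D\in\calE(n)}h(D)\le\sum_{w\in\calW}\ \sum_{x\in Y_n}|S_w(x)|^{2r}.
\]
The proposition now follows from Lemmas~\ref{Moments} and \ref{Net}.
\end{proof}

\section{Proof of Theorem~\ref{Main} and its corollaries}\label{Section4}

\subsection{The choice of levels}

We may assume that $0<\varepsilon\le1$. From now on $p$ is large in terms of $\varepsilon$, and the terms $o(1)$ depend only on $\varepsilon$ and $p$. We define
\[
A\coloneqq\frac{10}{\varepsilon},\qquad z\coloneqq(\log p)^A,\qquad y\coloneqq\left\lfloor\frac{\varepsilon\log p}{10\log(2z+1)}\right\rfloor,\qquad r\coloneqq\left\lceil\frac{\log p}{y}\right\rceil .
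\]
Let $\mathcal N$ be the set of products of $y$ distinct primes from $\calL(z)$. These integers are prime to $p$, and each has $M=2^y$ divisors. By the choice of $y$, we have
\begin{equation}\label{levels}
\#\mathcal N\le(2z)^y\le p^{\varepsilon/10}\qquad\text{and}\qquad\psi(n)\le(2z+1)^y\le p^{\varepsilon/10}\quad(n\in\mathcal N).
\end{equation}
Since $y\sim\varepsilon\log p/(10A\log\log p)$, we also have
\begin{equation}\label{rsize}
r\le\frac{20A}{\varepsilon}\log\log p\qquad\text{and}\qquad M^r\ge2^{\log p}\ge p^{2/3}.
\end{equation}

\begin{lemma}\label{Cover}
If $D\in\calD_p$ is not $z$-poor, then $D$ is split at some $n\in\mathcal N$.
\end{lemma}

\begin{proof}
At least $z/(8\log z)$ primes of $\calL(z)$ split in $\Q(\sqrt{-D})$, and at most $\log(4p)$ of them divide $D$. Since $z\ge(\log p)^{10}$ and $y\le\log p$, at least $y$ primes remain.
\end{proof}

\subsection{Proof of Theorem~\ref{Main}}

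We take $c\coloneqq\varepsilon^2/(400A)$. Then $\eta^{-1}=p^{o(1)}$, and hence $s=\deg P\le p^{o(1)}$. By \eqref{rsize}, we have $r!=p^{o(1)}$ and
\[
\left(\frac2\eta\right)^{2r}\le4^r\,p^{40Ac/\varepsilon}=p^{\varepsilon/10+o(1)}.
\]
Let $n\in\mathcal N$. By \eqref{points} and \eqref{levels} we have $\#Y_n\le2p$, so \eqref{rsize} gives $r!\,M^{-r}\#Y_n\le\sqrt p$. Proposition~\ref{OneLevel} then yields
\begin{equation}\label{En}
\sum_{D\in\calE(n)}h(D)\le p^{\varepsilon/10+o(1)}\,\psi(n)^2\sqrt p\le p^{1/2+3\varepsilon/10+o(1)}.
\end{equation}

Let $\calE$ be the set of all $D\in\calD_p$ with $|\bt_{\fP}(D;F,P)|>\eta h(D)$ for some $\fP\mid p$. By Lemma~\ref{Cover}, each $D\in\calE$ is either $z$-poor or lies in $\calE(n)$ for some $n\in\mathcal N$. Combining Lemma~\ref{Poor}, \eqref{levels} and \eqref{En}, we obtain
\[
\sum_{D\in\calE}h(D)\le p^{1/2+\varepsilon/2+o(1)}+p^{1/2+2\varepsilon/5+o(1)}\le p^{1/2+\varepsilon}
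\]
for all sufficiently large $p$.\qed

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary~\ref{Isogeny}]
We may assume that $\varepsilon\le1$. Apply Theorem~\ref{Main}, with $\varepsilon/4$ in place of $\varepsilon$, to $F=1$ and to each polynomial $P=aX$ with $1\le a\le\eta^{-1}$. The union $\calE$ of the exceptional sets satisfies
\[
\sum_{D\in\calE}h(D)\le\eta^{-1}p^{1/2+\varepsilon/4}.
\]
For $D\in\calD_p\setminus\calE$, the inequality \eqref{ET} with $H=\eta^{-1}$ gives $\delta(R_D)\ll\eta\log(1/\eta)$.

Call $t$ {\it bad} if the sets $R_D$ with $D\in\calE$ make up more than a proportion $\eta$ of $J_p(t)$. If $t$ is not bad, then \eqref{Jt} gives $\delta(J_p(t))\ll\eta\log(1/\eta)$. Hence $\delta(J_p(t))\le\eta^{1/2}$ for large $p$, which is the required inequality.

It remains to count the bad traces. If $4p-t^2\ge X$, then Siegel's theorem gives
\[
\#J_p(t)\ge h(4p-t^2)\gg_\varepsilon X^{1/2}p^{-\varepsilon/4}.
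\]
Each $R_D$ lies in $J_p(t)$ for at most six values of $t$. Therefore, the number of bad $t$ with $4p-t^2\ge X$ is
\[
\ll_\varepsilon\eta^{-2}p^{\varepsilon/2}(p/X)^{1/2}=p^{\varepsilon/2+o(1)}(p/X)^{1/2}.
\]
Part 1) follows on taking $X=\varepsilon p$. Part 2) follows on taking $X=p^{2/3}$, because only $O(p^{1/6})$ integers $t$ satisfy $0<4p-t^2<p^{2/3}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Joint}]
Choose compactly supported Lipschitz functions $F_1,F_2,\dots$ on $\Gamma\backslash\bbH$, each bounded by $1$, whose span is uniformly dense in $C_c(\Gamma\backslash\bbH)$. Apply Theorem~\ref{Main}, with $\varepsilon/2$ in place of $\varepsilon$, to those pairs $(F_i,aX)$ with $i\le\log p$ and $0<|a|\le\log p$ that are $\eta$-admissible. Let $\calE_p$ be the union of the exceptional sets, together with all $D\in\calD_p$ with $D\le p^{1/4}$. For large $p$, we have
\[
\sum_{D\in\calE_p}h(D)\le2(\log p)^2p^{1/2+\varepsilon/2}+p^{1/2}\le p^{1/2+\varepsilon}.
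\]

Now consider a sequence of triples $(p,D,\fP)$ as in the statement, and fix $i$ and $a\in\Z$. If $a\ne0$, then $(F_i,aX)$ is among the chosen pairs once $p$ is large, and so
\[
\frac1{h(D)}\sum_{Q\in\calQ_D}F_i(\alpha_Q)\,\e_p\bigl(a\,j_{\fP}(Q)\bigr)\longrightarrow0 .
\]
If $a=0$, then the same average tends to $\int F_i\,d\mu$ by Duke's theorem, because $D>p^{1/4}\to\infty$. The functions $F_i(\tau)e^{2\pi iax}$ span a uniformly dense subspace of $C_c((\Gamma\backslash\bbH)\times(\R/\Z))$, and the corollary follows.
\end{proof}

\end{document}
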